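\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cL{\mathcal{L}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\eps{\varepsilon}
\def\noi{\medskip\noindent}
\def\qed{\hfill$\Box$\par\medskip}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{\bf Radiation Damping and Asymptotic Stability of Ground States for the Wave-Schr\"odinger System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large time behaviour of the Wave-Schr\"odinger system with Yukawa coupling in space dimension 3, in the presence of a bound state. We prove that for all masses outside a closed countable set, the ground state is asymptotically stable under radial perturbations which are small in the energy space. The Schr\"odinger function converges to a ground state up to a phase, and the field converges to the static field of that ground state plus a free wave. The static field has an attractive Coulomb tail, which traps infinitely many modes accumulating at the threshold. We show that all of them are damped by the emission of waves. We assume no spectral condition, in particular no Fermi golden rule, and no decay of the data beyond finiteness of mass and energy.
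\end{abstract}

\noindent AMS Classification: Primary 35B40. Secondary 35B35, 35P25, 35Q40, 35Q55.

\noindent Key words: Asymptotic stability, long range interaction, radiation damping, Wave-Schr\"odinger system.

\section{Introduction}

This paper is concerned with the behaviour for large time of the solutions of the Wave-Schr\"odinger (WS) system
\begin{align}
i\partial_t u&=-\tfrac12\Delta u-Au, \label{S}\\
\partial_t^2A-\Delta A&=|u|^2, \label{W}
\end{align}
with unknowns $u:\R^{1+3}\to\mathbb C$ and $A:\R^{1+3}\to\R$.

The scattering theory of that system is of long range type. Ginibre and Velo \cite{GV1,GV2,GV3} constructed modified wave operators for asymptotic states of arbitrary size. Shimomura \cite{Sh} showed how to dispense with a support condition on those states, and his idea is used in \cite{GV2,GV3}. All the solutions obtained in that way disperse completely. The interaction is however attractive, and the system has bound states of every mass. Let $Q$ be the positive radial solution of the Choquard equation
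\begin{equation}\label{Cho}
-\tfrac12\Delta Q+\tfrac12Q=VQ,\qquad V=(-\Delta)^{-1}Q^2 ,
\end{equation}
and let $Q_\lambda(x)=\lambda^2Q(\lambda x)$, $V_\lambda(x)=\lambda^2V(\lambda x)$ for $\lambda>0$. Then $(e^{i\lambda^2t/2}Q_\lambda,V_\lambda)$ solves \eqref{S} \eqref{W}. It is the ground state of mass $\lambda\|Q\|_2^2$. A theory of the asymptotic behaviour of the WS system has to account for those solutions. They are orbitally stable by the variational argument of Cazenave and Lions \cite{CL}. The question treated here is whether nearby solutions actually converge to a ground state.

For nonlinear Schr\"odinger and Klein-Gordon equations with short range interactions there is a well developed theory of asymptotic stability, see for instance \cite{BP,Si,SW,BC,Cu,KMM}. In that theory the linearized equation has finitely many internal modes, and they are damped provided that certain coupling constants do not vanish. That condition, the Fermi golden rule, is often taken as an assumption. For systems related to the WS system, recent work covers small solutions of the Klein-Gordon-Schr\"odinger, Maxwell-Dirac and Dirac-wave systems \cite{BoC,HIS,Bo} and the radial dynamics near the unstable ground state of the Zakharov system \cite{GN}. We know of no result of asymptotic stability for the ground states of the WS system, nor for those of the Hartree equation obtained by omitting $\partial_t^2A$ in \eqref{W}.

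The difficulty comes again from the long range of the interaction. Since $V$ behaves as a positive multiple of $|x|^{-1}$ at infinity, the operator $-\frac12\Delta-V$ has infinitely many radial eigenfunctions. They extend arbitrarily far, and their eigenvalues accumulate at the bottom of the continuous spectrum. A small perturbation of a ground state can therefore be stored for an arbitrarily long time in a distant halo, and then come back. One has to prove infinitely many golden rules, with a uniform control at the threshold. One must also show that the halo does not reflect the emitted waves. Here one meets a difficulty which is central in \cite{GV1,GV2,GV3}, namely that $u$ can propagate along the light cone.

We now describe the method, and we state the main result afterwards. We consider radial solutions and positive times. We parametrize a solution close to a ground state as
\begin{equation}\label{dec}
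u=e^{i\theta}(Q_\lambda+w),\qquad A=V_\lambda+B,\qquad \int Q_\lambda w\,dx=0,
\end{equation}
where $\theta$ and $\lambda$ are real functions of time. We regard radial functions as even functions of $r\in\R$, we denote $\partial_r$ by a prime, and we define
\begin{equation}\label{var}
q_\lambda=rQ_\lambda,\qquad f=rw,\qquad a=rB,\qquad Z=r\partial_tA+a'.
\end{equation}
The even and odd parts of $Z$ are $a'$ and $r\partial_tA$, so that
\begin{equation}\label{BZ}
B(t,r)=\frac1{2r}\int_{-r}^rZ(t,s)\,ds .
\end{equation}
The WS system becomes the auxiliary system
\begin{align}
i\partial_tf&=-\tfrac12f''+(\dot\theta-A)f+F, \label{feq}\\
(\partial_t-\partial_r)Z&=2Q_\lambda\Re f+r^{-1}|f|^2-\dot\lambda\,\partial_\lambda(rV_\lambda)', \label{Zeq}
\end{align}
where
\begin{equation}\label{Fdef}
F=(\gamma-B)q_\lambda-i\dot\lambda\,\partial_\lambda q_\lambda,\qquad \gamma=\dot\theta-\lambda^2/2 .
\end{equation}

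The first step is linear. After rescaling, the time harmonic solutions of the linearized WS system satisfy
\begin{equation}\label{lin}
(\cL\mp\nu)f_\pm=Qa,\qquad -a''-k^2a=Q(f_++f_-),
\end{equation}
where $\cL=-\frac12\partial_r^2+\frac12-V$ and $k=\lambda\nu$. We prove that non radiating solutions of \eqref{lin} exist only for countably many pairs $(\nu,k)$. Embedded eigenvalues are known to disappear under generic perturbations taken from an infinite dimensional class \cite{AHS}, but here the mass is the only parameter. We show that a curve of non radiating solutions could be continued up to $k=\infty$, and would then be holomorphic in $k^{-2}$ at that point. This is incompatible with the existence of a singularity of $Q$ on the imaginary $r$ axis. The relation between complex singularities and very weak radiation is familiar from the work of Segur and Kruskal \cite{SK}. Our argument uses only Cauchy's formula and positivity, and requires no asymptotic computation.

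The second step is to prove that $f$ is square integrable in time, locally in space. The three main ingredients are the following.
\begin{itemize}
\item The field generated by $r^{-1}|f|^2$ is small, in spite of the propagation along the light cone.
\item The Coulomb force has the wrong sign in the Morawetz identity. We use that identity in the reverse direction, so as to estimate the halo in terms of $f$ on a bounded set.
\item By energy conservation the total radiated energy is small. By the first step, this controls $f$ on bounded sets.
\end{itemize}
The use of the radiated energy as a dissipation integral is taken from the work of Komech, Spohn and Kunze on classical particles \cite{KSK}. The use of virial identities for asymptotic stability in the energy space is in the spirit of Kowalczyk, Martel and Mu\~noz \cite{KMM}.

The main result is Proposition 5.1 below. Without the quantitative estimates, it reads as follows. The energy space for $(u,A,\partial_tA)$ is $\cH=H^1\oplus\dot H^1\oplus L^2$.

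\noi{\bf Proposition 1.1.} {\it There exists a closed and at most countable subset of $(0,\infty)$ such that the following holds for every $\lambda_*>0$ outside it. Let $(u,A)$ be a radial finite energy solution of \eqref{S} \eqref{W} with initial data sufficiently close to $(Q_{\lambda_*},V_{\lambda_*},0)$ in $\cH$. Then there exist $\lambda_+$ close to $\lambda_*$, a real function $\theta$ and a finite energy solution $A_0$ of the free wave equation such that, when $t\to\infty$,
\begin{gather*}
\|u(t)-e^{i\theta(t)}Q_{\lambda_+}\|_p\to0\qquad\hbox{for } 2<p<6,\\
\|\nabla(A(t)-V_{\lambda_+}-A_0(t))\|_2+\|\partial_t(A-A_0)(t)\|_2\to0 .
\end{gather*}}

Section 2 contains the notation, the known facts on ground states that we use, and some elementary estimates. In Section 3 we determine the exceptional masses (Proposition 3.1) and we derive a stationary estimate for the other ones (Proposition 3.2). In Section 4 we prove local decay for the auxiliary system (Proposition 4.1). In Section 5 we deduce the asymptotic behaviour of $(u,A)$ and we indicate what is left open.

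\section{Notation and preliminary estimates}

We write $\|\cdot\|_p$ for the norm in $L^p(\R^3)$ or in $L^p(\R)$, according to whether the variable is $x$ or $r$. We set $\jb r=(1+r^2)^{1/2}$ and $b\wedge c=\min(b,c)$. Countable means finite or countably infinite. For $\delta\in\R$, $L^2_\delta$ is the space of odd functions $y$ such that $e^{\delta|r|}y\in L^2(\R)$, and $H^m_\delta$ is the corresponding Sobolev space. The space $X$ consists of the odd functions for which
\begin{equation}\label{X}
\|y\|_X^2=\int\big(\jb r^{-2}|y|^2+\jb r^{-9/8}|y'|^2\big)dr<\infty .
\end{equation}
Its elements are polynomially bounded, and $\|y/r\|_2\le C\|y\|_X$ by Hardy's inequality. With the notation \eqref{var}, we have $\|w\|_{H^1}^2=2\pi\|f\|^2_{H^1}$ and $\|\nabla B\|_2^2+\|\partial_tA\|_2^2=2\pi\|Z\|_2^2$.

We define $\cL_\lambda=-\frac12\partial_r^2+\frac12\lambda^2-V_\lambda$, acting on odd functions, and we let $\Pi_\lambda$ be the orthogonal projection on the complement of $q_\lambda$. We omit the subscript when $\lambda=1$, and we replace it by $*$ when $\lambda=\lambda_*$.

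By a finite energy solution we mean a solution with $(u,A,\partial_tA)\in\mathcal C(\R,\cH)$ which conserves $\|u\|_2$ and the energy
\begin{equation}\label{E}
E_0(u)+\tfrac12\|\nabla(A-(-\Delta)^{-1}|u|^2)\|_2^2+\tfrac12\|\partial_tA\|_2^2,
\end{equation}
where $E_0(u)=\frac12\|\nabla u\|_2^2-\frac12\int|u|^2(-\Delta)^{-1}|u|^2$. It is classical that all data in $\cH$ generate such a solution (see \cite{Ba} and the references in \cite{GV1}). We use the following known results.

\noi{\bf Lemma 2.1.} {\it (1) {\rm(\cite{Li,CL})} Up to a phase and a translation, $Q_\lambda$ is the only minimizer of $E_0$ among the functions with the same $L^2$ norm. Every minimizing sequence is relatively compact in $H^1$ up to translations.

(2) {\rm(\cite{Le})} The operator $y\mapsto(-\frac12\Delta+\frac12-V)y-2Q(-\Delta)^{-1}(Qy)$ has no nonzero radial null vector in $L^2(\R^3)$.}

\medskip
The function $Q$ is smooth, and $Q$ and its derivatives are $O(e^{-\delta|r|})$ for all $\delta<1$. Furthermore
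\begin{equation}\label{Newton}
V_\lambda'(r)=-r^{-2}\int_0^rq_\lambda^2\,ds,\qquad (rV_\lambda)'=\int_{|r|}^\infty sQ_\lambda^2\,ds .
\end{equation}
The operator $\cL$ is nonnegative, its kernel is spanned by $q$, its eigenvalues are simple, and its essential spectrum is $[1/2,\infty)$.

The next lemma expresses orbital stability. From now on constants may depend on $\lambda_*$.

\noi{\bf Lemma 2.2.} {\it Let $\lambda_*>0$. For every sufficiently small $\eps>0$ there exists $\eps'>0$ with the following property. Any radial finite energy solution with initial data within distance $\eps'$ of $(Q_*,V_*,0)$ in $\cH$ has a decomposition \eqref{dec} with $\theta,\lambda\in\mathcal C^1$ and
\begin{equation}\label{small}
\|f\|_{H^1}+\|Z\|_2+|\lambda-\lambda_*|\le\eps\qquad\hbox{for all }t .
\end{equation}
Moreover $|A|\le C|r|^{-1/2}$ and
\begin{gather}
|\dot\lambda|\le C(\eps\wedge\|B\|_\infty)\|f\|_X,\qquad
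|\gamma|+\|\jb r^2F\|_2\le C(\eps\wedge\|B\|_\infty), \label{mod1}\\
\|F+\Pi_*(Bq_*)\|_2\le C\eps\|B\|_\infty . \label{mod2}
\end{gather}}

\noindent{\bf Proof.} By the conservation laws, $E_0(u(t))$ stays close to its minimum and the last two terms of \eqref{E} stay small. By Lemma 2.1 and radial symmetry, the solution stays close to the circle $\{(e^{i\theta}Q_*,V_*,0)\}$ in $\cH$. Since $\int q_\lambda\partial_\lambda q_\lambda>0$ and $u\in\mathcal C^1(\R,H^{-1})$, the implicit function theorem yields \eqref{dec} and \eqref{small}. From \eqref{BZ} we get $|B|\le\eps|r|^{-1/2}$, whence the bound on $A$.

Differentiating $\int q_\lambda f=0$ and using \eqref{feq} and $\cL_\lambda q_\lambda=0$, we obtain
\[
\gamma\int q_\lambda^2-\int Bq_\lambda(q_\lambda+f)=i\dot\lambda\int(q_\lambda-f)\partial_\lambda q_\lambda .
\]
The imaginary part gives the estimate of $\dot\lambda$. The real part gives that of $\gamma$, and also
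\[
\gamma=\Big(\int q_*^2\Big)^{-1}\int Bq_*^2+O(\eps\|B\|_\infty).
\]
The estimates of $F$ follow from \eqref{Fdef}. \qed

We next collect some properties of the ordinary differential equation $(\cL-\nu)y=S$.

\noi{\bf Lemma 2.3.} {\it Let $\delta>0$, $S\in L^2_\delta$, and let $y$ be an odd solution of $(\cL-\nu)y=S$.

(1) If $\delta<\Re\sqrt{1-2\nu}$ and $y\in L^2_{-\delta}$, then $y\in H^2_\delta$.

(2) If $\nu>1/2$ and $\xi=\sqrt{2\nu-1}$, then for $r>0$ we have $y=y_0+y_1$, where $e^{\delta r}y_1\in H^2(\R^+)$ and $(\cL-\nu)y_0=0$. Unless $y_0=0$, the function $|y_0'|^2+\xi^2|y_0|^2$ has a finite positive limit at infinity. In particular $y\in L^2$ implies $y\in H^2_\delta$.

(3) Every nonzero solution of $(\cL-\frac12)y_0=0$ satisfies $\ln(|y_0|+|y_0'|)=o(r)$ at infinity.}

\noi{\bf Proof.} (1) The operator $-\frac12\partial_r^2+\frac12-\nu$ is invertible on $L^2_{\delta}$ and on $L^2_{-\delta}$, with the same convolution kernel. Write $V$ as the sum of a compactly supported function, whose contribution is added to $S$, and of a uniformly small one, which is treated by a Neumann series in both spaces.

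(2) The derivative of $|y_0'|^2+(\xi^2+2V)|y_0|^2$ is $2V'|y_0|^2$, and $V'\in L^1$. This gives the limit, and shows that all homogeneous solutions are bounded. One then defines $y_1$ by variation of constants from infinity.

(3) For any $\kappa>0$, the logarithmic derivative of $|y_0'|^2+\kappa^2|y_0|^2$ has modulus at most $\kappa$ for large $r$. \qed

For odd $S$ we define the outgoing solution of $-a''-k^2a=S$ by
\[
(G(k)S)(r)=\frac i{2k}\int\big(e^{ik|r-s|}-1\big)S(s)\,ds .
\]
The term $-1$ does not contribute, and shows that $k=0$ is a regular point. We also define
\[
K_\lambda(k)=Q_\lambda G(k)Q_\lambda,\qquad \Phi_\lambda(k,g)=\int\sin(kr)\,Q_\lambda g\,dr .
\]

\noi{\bf Lemma 2.4.} {\it (1) For $\Im k>-1/4$, $K(k)$ is a holomorphic family of compact operators from $L^2_{-1/4}$ to $L^2_{1/2}$, with norm at most $C(1+|k|)^{-1}$.

(2) Let $g\in L^2_{-1/4}$, $|\Im k|<1/4$ and $\Phi(k,g)=0$. Then $G(k)Qg=G(-k)Qg$.

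(3) Let $g\in L^2_{-1/4}$ and $k>0$. The equation $-a''-k^2a=Qg$ has an odd solution in $L^2$ if and only if $\Phi(k,g)=0$. In that case $a=G(k)Qg\in H^2_{1/2}$.}

\noi{\bf Proof.} The kernel of $G(k)$ is bounded by $C(1+|k|)^{-1}\jb{r-s}e^{|r-s|/4}$, which gives (1) in Hilbert-Schmidt norm. Parts (2) and (3) follow from the identities
\begin{gather*}
(G(k)-G(-k))Qg=ik^{-1}\sin(kr)\,\Phi(k,g),\\
G(k)Qg=\frac{e^{ikr}}{2k}\Phi(k,g)-\frac1k\int_r^\infty\sin(k(s-r))\,(Qg)(s)\,ds ,
\end{gather*}
since any odd solution differs from $G(k)Qg$ by a multiple of $\sin kr$. \qed

We finally recall two standard tools in space dimension 1. The first one is the Strichartz inequality
\begin{equation}\label{Str}
\|g\|_{L^4(I,L^\infty)}\le C\big(\|g(t_0)\|_2+\|i\partial_tg+\tfrac12g''\|_{L^1(I,L^2)}\big),\qquad t_0\in I .
\end{equation}
The second one is the Morawetz identity. Let $i\partial_tg=-\frac12g''+(\dot\theta-A)g+\Gamma$, and let $\phi(r)$ be real and bounded together with its derivatives. Then
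\begin{equation}\label{Mor}
\frac d{dt}\int\phi\,\Im(\bar gg')=\int\Big(\phi'|g'|^2-\tfrac14\phi'''|g|^2+\phi A'|g|^2+\Re\big(\bar\Gamma(2\phi g'+\phi'g)\big)\Big).
\end{equation}
In our applications $g$ is continuous in $H^1$ and $Ag$, $\Gamma$ are bounded in $L^2$, so that \eqref{Mor} is justified by regularization in $r$.

\section{Non radiating solutions of the linearized system}

In this section we first take $\lambda=1$, and we treat $\nu$ and $k$ in \eqref{lin} as independent parameters. In order to remove the singularity at $\nu=0$, we use the variables $z=\nu^2$, $\zeta=k^2$ and the system for odd functions $(h,a)$
\begin{equation}\label{hsys}
(\cL^2-z)h=2\Pi Qa,\qquad -a''-\zeta a=Q\cL h,\qquad \int qh=0 .
\end{equation}
For $\nu\ne0$, a solution of \eqref{hsys} yields a solution of \eqref{lin} with $f_++f_-=\cL h$, namely
\begin{equation}\label{fpm}
f_\pm=\tfrac12(\cL\pm\nu)h\mp\nu^{-1}(1-\Pi)Qa .
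\end{equation}

We define two sets of parameters.
\begin{itemize}
\item $\cD_0$ is the set of $(z,\zeta)\in\R\times(0,\infty)$ for which \eqref{hsys} has a nonzero solution in $H^4\oplus H^2$.
\item $\cD_1$ is the set of $(1/4,\zeta)$, $\zeta>0$, for which \eqref{hsys} has a nonzero solution with $a\in L^2$ and with $h$, $\cL h$ polynomially bounded.
\end{itemize}
The set $\cD_1$ accounts for the accumulation of eigenvalues at the threshold. In both cases Lemma 2.4 gives, with $k=\sqrt\zeta$,
\begin{equation}\label{red}
(\cL^2-z)h=2\Pi K(k)\cL h,\qquad \Phi(k,\cL h)=0 .
\end{equation}

We note two properties of $\cD_0$. First, since $\|2\cL(\cL^2-z)^{-1}\|\le|z|^{-1/2}$ for $z<0$, it follows from \eqref{red} that $z$ is bounded below on $\cD_0$. Second, we can apply Lemma 2.3 to each factor of $\cL^2-z=(\cL-\nu)(\cL+\nu)$. This shows that for $z\neq1/4$, the solutions in $H^4\oplus H^2$ satisfy
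\begin{equation}\label{expd}
(h,a)\in H^4_\delta\oplus H^2_\delta\qquad\hbox{for }0<\delta<\delta(z),
\end{equation}
where $\delta(z)=\frac12\wedge(1-2\sqrt z)^{1/2}$ for $0\le z<1/4$ and $\delta(z)=\frac12$ otherwise. It will be important that $\delta(z)$ does not tend to zero when $z$ tends to $1/4$ from above.

We now study the ground state on the imaginary axis.

\noi{\bf Lemma 3.1.} {\it There exists $s_0$, $0<s_0<\infty$, such that $Q$ and $V$ extend holomorphically to the disc $|r|<s_0$, such that
\[
P(s)=Q(is),\qquad U(s)=2V(is)-1
\]
are power series in $s^2$ with positive coefficients, and such that $P+U$ is unbounded on $[0,s_0)$.}

\noi{\bf Proof.} In terms of $P$ and $U$, \eqref{Cho} becomes
\begin{equation}\label{PU}
P''+2s^{-1}P'=UP,\qquad U''+2s^{-1}U'=2P^2 .
\end{equation}
We have $P(0)>0$. We also have $U(0)>0$, because $V$ is maximal at zero and $\int(2V-1)Q^2dx=\|\nabla Q\|_2^2$. The coefficients of $s^{2n}$ are determined by
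\[
(2n+2)(2n+3)\,(P_{n+1},U_{n+1})=\sum_{j=0}^n(U_jP_{n-j},\,2P_jP_{n-j}).
\]
Let $c$ and $c'$ be the smaller and the larger of $P_0$, $U_0$. Using the identity $\sum_j(j+1)(n-j+1)=(n+1)(n+2)(n+3)/6$, we obtain by induction
\[
c\,(n+1)(c/24)^n\le P_n,\,U_n\le (c')^{n+1}.
\]
The smaller radius of convergence $s_0$ of the two series is therefore positive and finite. The series represent $Q$ and $V$, by the uniqueness of regular radial solutions with given values at zero. If $P+U$ were bounded on $[0,s_0)$, the solution of \eqref{PU} would extend holomorphically to a neighborhood of $s_0$. This is excluded by Pringsheim's theorem on series with positive coefficients. \qed

The next lemma is the main point of this section. It shows that a mode cannot be non radiating for all large $k$. For $k_1\ge1$ we set
\[
\Omega=\{k\in\mathbb C:\ |k|>k_1,\ \Im k>-1/4\}.
\]

\noi{\bf Lemma 3.2.} {\it Let $e>0$ and let $\psi$ be a nonzero odd solution of $\cL\psi=e\psi$. There is no holomorphic map $k\mapsto(\nu,f_+,f_-)$ from $\Omega$ to $\mathbb C\oplus L^2_{-1/4}\oplus L^2_{-1/4}$ with the following three properties, where $g=f_++f_-$ and $a=G(k)Qg$.

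(i) $(f_+,f_-,a)$ solves \eqref{lin}.

(ii) $g\to\psi$ in $L^2_{-1/4}$ when $|k|\to\infty$.

(iii) $(\nu,f_+,f_-,a)$ takes the same value at $k$ and $-k$ whenever both belong to $\Omega$.}

\noi{\bf Proof.} Assume that such a map exists. We may take $\psi'(0)=1$. By (iii), $(\nu,f_\pm,a)$ extends to an even function for $|k|>k_1$, and is therefore a holomorphic function of $\zeta=k^2$ for $|\zeta|>k_1^2$. By (ii) and Lemma 2.4, $g\to\psi$ and $a\to0$ in $L^2_{loc}$ when $\zeta\to\infty$. Since $a=-\zeta^{-1}(a''+Qg)$, Cauchy's formula gives
\begin{equation}\label{Cau}
Q(r)\psi(r)=-\frac1{2\pi i}\oint_{|\zeta|=2k_1^2}a(\zeta,r)\,d\zeta
\end{equation}
for real $r$.

On the circle of integration, $\nu$ and the Cauchy data of $(f_\pm,a)$ at $r=0$ are continuous in $\zeta$. By \eqref{lin} and Lemma 3.1, $f_\pm$, $a$ and $\psi$ are holomorphic for $|r|<s_0$, and \eqref{Cau} holds in that disc. For $r=is$, the system \eqref{lin} reads
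\[
\partial_s^2f_\pm=(U\pm2\nu)f_\pm+2Pa,\qquad \partial_s^2a=\zeta a+P(f_++f_-).
\]
Hence $y_1=|f_+(is)|+|f_-(is)|$ and $y_2=|a(is)|$ satisfy
\begin{equation}\label{Vol}
\begin{aligned}
y_1(s)&\le Cs+\int_0^s(s-\sigma)\big((U+M^2)y_1+4Py_2\big)(\sigma)\,d\sigma,\\
y_2(s)&\le Cs+\int_0^s(s-\sigma)\big(Py_1+M^2y_2\big)(\sigma)\,d\sigma
\end{aligned}
\end{equation}
for $0\le s<s_0$, with $C$ and $M$ uniform on the circle.

The system \eqref{PU} is invariant under $(P,U)\mapsto\lambda^2(P,U)(\lambda\,\cdot)$. Differentiating at $\lambda=1$, we find that
\[
Y_1=4s(2P+sP'),\qquad Y_2=s(2U+sU')
\]
satisfy $Y_1''=UY_1+4PY_2$ and $Y_2''=PY_1$. Moreover $Y_j(0)=0$ and $Y_j'>0$ on $[0,s_0)$. For large $C_1$, the functions $C_1e^{Ms}Y_j$ therefore satisfy the reverse of the inequalities \eqref{Vol}. Since the kernel is nonnegative, we obtain $y_j\le C_1e^{Ms}Y_j$.

On the other hand $\Psi(s)=-i\psi(is)$ satisfies $\Psi''=(U+2e)\Psi$, $\Psi(0)=0$, $\Psi'(0)=1$, whereas $(sP)''=U\,sP$. By comparison, $\Psi\ge sP/P(0)$. Substituting both estimates into \eqref{Cau} yields
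\[
P^2\le C(U+U')\qquad\hbox{on }[0,s_0).
\]
By \eqref{PU}, this implies $U''\le C(U+U')$. Thus $U$ and $U'$ are bounded on $[0,s_0)$, and so is $P$. This contradicts Lemma 3.1. \qed

We next describe $\cD_0$ near its accumulation points. We call \emph{arc} a subset of $\cD_0$ which is the graph of a continuous strictly decreasing function $\zeta=\Lambda(z)$ on an open interval.

\noi{\bf Lemma 3.3.} {\it Let $(z_n,\zeta_n)$ be distinct points of $\cD_0$ converging to $p_0=(z_0,\zeta_0)$, with $\zeta_0>0$. Assume either that $z_0\ne1/4$, or that $z_n>1/4$ for all $n$. Then $p_0$ lies on an arc.}

\noi{\bf Proof.} By \eqref{expd}, for all small $\delta>0$ the solutions associated with $(z_n,\zeta_n)$, $n$ large, belong to
\[
\mathcal Y=\Big\{(h,a)\in H^4_\delta\oplus H^2_\delta:\ \int qh=0\Big\}.
\]
We write \eqref{hsys} as $\mathcal T(p)(h,a)=0$, where $p=(z,\zeta)$ and $\mathcal T(p):\mathcal Y\to L^2_\delta\oplus L^2_\delta$. The operator $\mathcal T(p_0)$ is a compact perturbation of the diagonal operator with symbols $\frac14(1+\xi^2)^2-z_0$ and $\xi^2-\zeta_0$. We choose $\delta$ so that those symbols do not vanish for $\Im\xi=\pm\delta$. The diagonal operator is then bounded below, by Plancherel's theorem with the weights $e^{\pm\delta r}$. Hence $\mathcal T(p_0)$ has closed range and a finite dimensional kernel $\mathcal N$.

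For real $p$ we may work with real functions. For $p$ near $p_0$, the projection of the equation on the range of $\mathcal T(p_0)$ determines the component orthogonal to $\mathcal N$ in terms of the component in $\mathcal N$. Its solutions thus form the range of an injective map $\iota(p):\mathcal N\to\mathcal Y$, analytic in $p$. Therefore $\ker\mathcal T(p)=\iota(p)\ker m(p)$, where $m=(\mathcal T\iota)^*\mathcal T\iota$ is a real analytic square matrix.

The point $p_0$ is a non isolated zero of $\det m$. By the curve selection lemma \cite{Lo}, there is a nonconstant real analytic curve $p(\tau)=(z(\tau),\zeta(\tau))$ with $p(0)=p_0$ and $\det m(p(\tau))\equiv0$. The matrix $m(p(\tau))$ has a null vector which is meromorphic in $\tau$. After multiplication by a power of $\tau$, that vector is analytic and nonzero at $\tau=0$. We obtain solutions $(h_\tau,a_\tau)\in\mathcal Y$ of \eqref{hsys} at $p(\tau)$, which are holomorphic and nonzero for small complex $\tau$ and real for real $\tau$.

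Multiply the first equation for $\tau$ by $\cL h_\sigma$, use the second equation for $\sigma$, and antisymmetrize in $(\tau,\sigma)$. This gives
\[
(z(\tau)-z(\sigma))\int h_\tau\cL h_\sigma+2(\zeta(\tau)-\zeta(\sigma))\int a_\tau a_\sigma=0 .
\]
By \eqref{hsys}, the vanishing of either $h_0$ or $a_0$ would imply that of the other. Both integrals are therefore positive at $\tau=\sigma=0$, so that
\[
\zeta(\tau)-\zeta(\sigma)=-c(\tau,\sigma)(z(\tau)-z(\sigma)),\qquad c(0,0)>0,
\]
with $c$ holomorphic.

In particular $z(\tau)$ is not constant, and its range contains a complex neighborhood of $z_0$. On that neighborhood the relation $\Lambda(z(\tau))=\zeta(\tau)$ defines a single valued Lipschitz function $\Lambda$. It is holomorphic away from $z_0$, hence also at $z_0$, and $\Lambda'(z_0)=-c(0,0)<0$. It is real at real points accumulating at $z_0$, hence at all real points near $z_0$. Its real graph near $z_0$ is the required arc. \qed

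We can now prove the first main result of this section.

\noi{\bf Proposition 3.1.} {\it The sets $\cD_0$ and $\cD_1$ are countable. In particular so is
\begin{equation}\label{Edef}
\cE=\big\{(\zeta/z)^{1/2}:\ (z,\zeta)\in\cD_0\cup\cD_1,\ z>0\big\}.
\end{equation}}

\noindent{\bf Proof.} \underline{The set $\cD_1$.} Let $\psi$ be a nonzero odd solution of $\cL\psi=\frac12\psi$. Let $JS$ be the solution of $(\cL-\frac12)y=S$ with zero Cauchy data at $r=0$. By Lemma 2.3, part (3), $\psi\in L^2_{-1/4}$ and $J_1=J+(\cL+\frac12)^{-1}$ is bounded from $L^2_{1/2}$ to $L^2_{-1/4}$.

Let $(1/4,k^2)\in\cD_1$ with $k>0$. By Lemma 2.3, part (1), the functions \eqref{fpm} with $\nu=1/2$ are of the form
\begin{equation}\label{thr}
f_+=c\psi+JQa,\qquad f_-=(\cL+\tfrac12)^{-1}Qa,\qquad a=G(k)Qg,
\end{equation}
where $g=f_++f_-\ne0$. Hence $(1-J_1K(k))g=c\psi$. By Lemma 2.4 and the analytic Fredholm theorem, $1-J_1K(k)$ is invertible on $L^2_{-1/4}$ for large $|k|$, and has a meromorphic inverse for $\Im k>-1/4$. Let $g(k)=(1-J_1K(k))^{-1}\psi$. Outside the poles of the inverse, $(1/4,k^2)\in\cD_1$ implies $\Phi(k,g(k))=0$.

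If $\cD_1$ is uncountable, then $\Phi(k,g(k))$ vanishes identically for $|\Im k|<1/4$. By Lemma 2.4, part (2), $g(k)$ then also solves the equation which defines $g(-k)$. For large $k_1$, the functions \eqref{thr} with $c=1$ and $g=g(k)$ thus have all the properties listed in Lemma 3.2, with $\nu=e=1/2$. This is impossible.

\medskip
\underline{The set $\cD_0$.} Assume that $\cD_0$ is uncountable. Its points with $z=1/4$ belong to $\cD_1$, so that $\cD_0$ has an accumulation point with $z\ne1/4$ and $\zeta>0$. By Lemma 3.3, the union $\mathcal A$ of all arcs is not empty.

We first follow $\mathcal A$ up to $\zeta=\infty$. Write $(z',\zeta')\succ(z,\zeta)$ if $z'<z$ and $\zeta'>\zeta$. For $p\in\mathcal A$, the set of $p'\in\mathcal A$ with $p'\succ p$ is not empty. Let $\bar\zeta(p)\le\infty$ be the supremum of $\zeta'$ on that set. We choose inductively $p_n=(z_n,\zeta_n)\in\mathcal A$ with
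\[
p_{n+1}\succ p_n,\qquad \zeta_{n+1}\ge n\wedge(\bar\zeta(p_n)-1/n).
\]
The sequence $z_n$ decreases strictly to a finite limit $z_\infty$. If $\zeta_n$ had a finite limit $\zeta_\infty$, Lemma 3.3 would apply, even for $z_\infty=1/4$. It would give a point $(z',\zeta')\succ(z_\infty,\zeta_\infty)$ in $\mathcal A$. Then $\bar\zeta(p_n)\ge\zeta'>\zeta_\infty$ for all $n$, contrary to the choice of $p_{n+1}$. Thus $\zeta_n\to\infty$.

We next identify $z_\infty$. As in the proof of Lemma 3.3, we choose $\delta>0$ small so that the associated solutions $h_n$ belong to $H^4_\delta$ for large $n$, and so that $\cL^2-z_\infty:H^4_\delta\to L^2_\delta$ has closed range and finite dimensional kernel. We normalize $h_n$ in $H^4_\delta$. By \eqref{red} and Lemma 2.4, $(\cL^2-z_\infty)h_n\to0$ in $L^2_\delta$. A subsequence therefore converges to an exponentially decaying eigenfunction $\psi$ of $\cL^2$, orthogonal to $q$. Hence $\cL\psi=e\psi$ with $e>0$ and $z_\infty=e^2$. By Lemma 2.3, parts (2) and (3), we have $e<1/2$. Thus $e^2$ is a simple isolated eigenvalue of $\cL^2$.

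We now apply analytic perturbation theory \cite{Ka} in the orthogonal complement of $q$. For large $k_1$ and $k\in\Omega$, the operator $\cL^2-2\Pi K(k)\cL$ has exactly one eigenvalue $z(k)$ in a fixed small disc centered at $e^2$, and that eigenvalue is simple. Let $h(k)$ be the eigenvector whose component along $\psi$ is $e^{-1}\psi$. Then $(z(k),h(k))$ is holomorphic, and tends to $(e^2,e^{-1}\psi)$ in $\mathbb C\oplus H^4$ when $|k|\to\infty$.

For large $n$, we apply \eqref{red} along an arc through $p_n$. We find that $\Phi(k,\cL h(k))=0$ on a real interval, and therefore on the component of $\Omega\cap(-\Omega)$ where $\Re k>0$. On that component, by Lemma 2.4, part (2), $h(k)$ is also an eigenvector of $\cL^2-2\Pi K(-k)\cL$, with eigenvalue $z(k)$. By uniqueness, $z$, $h$ and $a=G(k)Q\cL h$ take the same values at $k$ and $-k$. The functions \eqref{fpm} with $\nu=z(k)^{1/2}$ then have all the properties listed in Lemma 3.2, which is again impossible. \qed

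We now convert that result into an estimate. We fix a real even function $\eta\in\mathcal C_0^\infty((-1,1))$ such that
\[
\int\eta=1,\qquad \hat\eta(\xi)\equiv\int\eta(r)\cos(\xi r)\,dr>0\quad\hbox{for all }\xi\in\R .
\]
One can take a multiple of $e^{-r^2}(\eta_1*\eta_1)$, where $\eta_1$ is a real even test function with small support. For $0<M\le\infty$ we define the seminorm
\[
[y]_M^2=\int_{|r|<M}\jb r^{-3/4}|\eta''*y|^2\,dr ,
\]
which serves to exclude Schr\"odinger waves of positive energy. For $f_\pm\in X$, $g=f_++f_-$ and $\nu\in\R$ we define the defect
\[
D_M(\nu,f_+,f_-)=|\Phi_*(\nu,g)|^2+\sum_\pm\Big(\big\|(\cL_*\mp\nu)f_\pm-\Pi_*K_*(\nu)g\big\|^2_{L^2(-M,M)}+\Big|\int q_*f_\pm\Big|^2\Big).
\]

\noi{\bf Proposition 3.2.} {\it Let $\lambda_*\notin\cE$ and let $R_0,\nu_0,\kappa>0$. There exists $M$, $1\le M<\infty$, such that for $|\nu|\le\nu_0$ and all $f_\pm\in X$,
\begin{equation}\label{stat}
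\sum_\pm\|f_\pm\|^2_{L^2(-R_0,R_0)}\le\kappa\sum_\pm\big(\|f_\pm\|_X^2+[f_\pm]_M^2\big)+M\,D_M(\nu,f_+,f_-).
\end{equation}}

\noindent{\bf Proof.} Otherwise there is a counterexample for each integer $M$, with left-hand side equal to 1. Along a subsequence, $\nu$ converges, and $f_\pm$ converge weakly in $X$ and locally uniformly. The limit satisfies $(f_+,f_-)\neq0$, $[f_\pm]_\infty<\infty$ and $D_M=0$ for all $M$. With $a=G(\nu)Q_*g$ we thus have
\[
(\cL_*\mp\nu)f_\pm=\Pi_*Q_*a,\qquad \Phi_*(\nu,g)=0,\qquad \int q_*f_\pm=0,
\]
where $\Pi_*Q_*a$ decays exponentially. We use Lemmas 2.1, 2.3 and 2.4 in rescaled form.

Let first $\nu=0$. Then $f_\pm\in H^2$. The difference $f_+-f_-$ is both proportional and orthogonal to $q_*$, so that $f_+=f_-$. Furthermore $(\cL_*-2K_*(0))f_+$ is a multiple of $q_*$. Differentiating $\cL_\lambda q_\lambda=0$ gives $(\cL_\lambda-2K_\lambda(0))\partial_\lambda q_\lambda=-\lambda q_\lambda$. By Lemma 2.1, part (2), $f_+$ is therefore a multiple of $\partial_\lambda q_\lambda$ at $\lambda=\lambda_*$. Since that function is not orthogonal to $q_*$, we get $f_\pm=0$, a contradiction.

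Let now $\nu\ne0$. By Lemma 2.4, part (2), we may assume that $\nu>0$, after exchanging $f_+$ and $f_-$ if necessary. Then $a,f_-\in H^2$. If $\nu<\lambda_*^2/2$, then also $f_+\in H^2$.

If $\nu>\lambda_*^2/2$, we write $f_+=y_0+y_1$ as in Lemma 2.3, part (2), with $\xi^2=2\nu-\lambda_*^2$. For $r\to\infty$ and $|s|\le1$ we have
\[
y_0(r+s)=y_0(r)\cos\xi s+\xi^{-1}y_0'(r)\sin\xi s+o(1),
\]
so that $\eta''*y_0=-\xi^2\hat\eta(\xi)y_0+o(1)$. If $y_0\ne0$, the integral of $|\eta''*f_+|^2$ over $[r,r+1]$ is bounded below for large $r$, which contradicts $[f_+]_\infty<\infty$. Hence $f_+\in H^2$ in that case also.

Finally $h=\nu^{-1}(f_+-f_-)$ satisfies $\cL_*h=g$ and $(\cL_*^2-\nu^2)h=2\Pi_*Q_*a$, and $h\neq0$. Therefore $(\lambda_*^2h,a)(r/\lambda_*)$ solves \eqref{hsys} with $z=\nu^2/\lambda_*^4$ and $\zeta=\nu^2/\lambda_*^2$. The pair $(z,\zeta)$ belongs to $\cD_0$ if $\nu\ne\lambda_*^2/2$, and to $\cD_1$ if $\nu=\lambda_*^2/2$. In both cases $\lambda_*\in\cE$, contrary to the assumption. \qed

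\section{Local decay for the auxiliary system}

In this section we consider a solution as in Lemma 2.2, with $\eps\le1$, on an interval $[0,T]$ with $T\ge2$. Double integrals are taken over $0\le t\le T$ and $r\in\R$, and $L^pL^q$ stands for $L^p([0,T],L^q(\R))$. Constants are independent of $T$ and $\eps$. We define the finite quantities
\[
N=\eps+\Big(\int_0^T\|f\|_X^2\,dt\Big)^{1/2},\qquad N_0=\|\jb r^{-1}f\|_{L^2L^2},\qquad \eps_1=\eps(1+N),
\]
so that $N_0\le N$ and $\eps_1\le2N$. Our purpose is to prove that $N\le C\eps$. The assumption $\lambda_*\notin\cE$ will be used only in the last step.

For a function $S(t,r)$, we define its integrals along light rays by
\[
S^\sharp(s)=\int_0^T|S(t,s-t)|\,dt .
\]
By the Minkowski and Schwarz inequalities,
\begin{equation}\label{Mink}
\|S^\sharp\|_2\le C\|\jb rS\|_{L^2L^2}.
\end{equation}
That estimate suffices for localized sources. The next lemma treats the source which is not localized.

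\noi{\bf Lemma 4.1.} {\it The following estimate holds:}
\begin{equation}\label{cone}
\big\|(r^{-1}|f|^2)^\sharp\big\|_2\le C\eps N .
\end{equation}

\noindent{\bf Proof.} For $|r|\le1$ we have $|f|^2/|r|\le C\eps\|f\|_X$, and \eqref{Mink} applies. Let $\chi$ be smooth, supported in $1/2\le|r|\le4$ and equal to 1 for $1\le|r|\le2$. For dyadic $R\ge1$, let $\chi_R(r)=\chi(r/R)$ and
\[
m_R=(|\chi_Rf|^2)^\sharp,\qquad n_R=(|\chi_Rf'|^2)^\sharp .
\]
We have to estimate $\sum_RR^{-1}m_R$ in $L^2$. Only the times in $I=[0,T]\cap[s-4R,s+4R]$ contribute to $m_R(s)$ and $n_R(s)$. By the definition of $N$,
\begin{equation}\label{mn}
\sum_RR^{-2}\int m_R\,ds\le CN^2,\qquad \int n_R\,ds\le CR^{9/8}N^2 .
\end{equation}

We derive two pointwise bounds for $m_R$. The function $g=e^{i\theta}\chi_Rf$ satisfies
\[
i\partial_tg+\tfrac12g''=e^{i\theta}\big(\chi_R(F-Af)+\chi_R'f'+\tfrac12\chi_R''f\big).
\]
By Lemma 2.2, the right-hand side is $O(\eps R^{-1/2})$ in $L^2$. On any interval of length at most $R^{1/2}$, \eqref{Str} and the Schwarz inequality give $\int\|g\|_\infty^2dt\le C\eps^2R^{1/4}$. Covering $I$ by $O(R^{1/2})$ such intervals, we obtain
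\begin{equation}\label{m1}
m_R\le C\eps^2R^{3/4}.
\end{equation}

Next let $j=\Im(\bar ff')$, so that $\partial_t|f|^2+j'=2\Im(\bar fF)$. For almost every $s$,
\[
\frac d{dt}\int_{s-t}^\infty\chi_R^2|f|^2dr=\big(\chi_R^2(|f|^2+j)\big)(t,s-t)+\int_{s-t}^\infty\big((\chi_R^2)'j+2\chi_R^2\Im(\bar fF)\big)dr .
\]
The last integral is $O(\eps^2/R)$. Integrating over $I$ and using $2|j|\le|f|^2+|f'|^2$, we obtain
\begin{equation}\label{m2}
m_R\le C_0\eps^2+n_R .
\end{equation}

We split $m_R=m_R^-+m_R^+$, according to whether $m_R\le2C_0\eps^2$ or not. Then
\[
\Big(\sum_RR^{-1}m_R^-\Big)^2\le2\sum_RR^{-1}m_R\sum_{R'\ge R}2C_0\eps^2/R'\le C\eps^2\sum_RR^{-2}m_R,
\]
and the integral of the last sum is estimated by \eqref{mn}. On the other hand $m_R^+\le2n_R$ by \eqref{m2}. By \eqref{m1} and \eqref{mn}, this gives
\[
\|R^{-1}m_R^+\|_2^2\le C\eps^2R^{-5/4}\int n_R\,ds\le C\eps^2N^2R^{-1/8}.
\]
Taking square roots and summing over $R$ completes the proof. \qed

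We can now estimate the field. Let $\beta(t)$ be the piecewise linear function which vanishes outside $[0,T]$ and equals 1 on $[1,T-1]$. Let $Z_1$ be defined for all $t\in\R$ by
\begin{equation}\label{Z1}
(\partial_t-\partial_r)Z_1=S_1\equiv2Q_*\Re(\beta f),\qquad Z_1=0\quad\hbox{for }t\le0 ,
\end{equation}
and let $Z_2=Z-Z_1$ on $[0,T]$. We define $B_1$ and $B_2$ from $Z_1$ and $Z_2$ by \eqref{BZ}. Since $S_1$ is odd, $a_1=rB_1$ is the retarded solution of $\partial_t^2a_1-a_1''=S_1$.

\noi{\bf Lemma 4.2.} {\it The following estimates hold:
\begin{gather}
\|B_1\|_{L^2(\R,L^\infty)}\le CN_0,\qquad \|B_2\|_{L^2L^\infty}\le C\eps_1, \label{B12}\\
\sup_t\|Z_1(t)\|_2+\|B_1\|_{L^2([T,\infty),L^\infty)}\le C\eps_1, \label{rad}\\
\iint_{|r|\ge2|y|}|B'(t,r+y)|\,|f(t,r)|^2\le C\eps N^2\qquad\hbox{for all }y\in\R. \label{force}
\end{gather}}

\noindent{\bf Proof.} The source of $Z_2$ is
\[
S_2=2(Q_\lambda-\beta Q_*)\Re f+r^{-1}|f|^2-\dot\lambda\,\partial_\lambda(rV_\lambda)' .
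\]
By \eqref{Mink}, \eqref{cone}, \eqref{Newton} and Lemma 2.2,
\begin{equation}\label{Ssharp}
\|S_1^\sharp\|_2\le CN_0,\qquad \|S_2^\sharp\|_2\le C\eps_1 .
\end{equation}
Integration along light rays gives $|Z_j(t,r)|\le\mathcal Z_j(t+r)$, where $\mathcal Z_1=S_1^\sharp$ and $\mathcal Z_2=|Z(0,\cdot)|+S_2^\sharp$. By \eqref{BZ}, $\|B_j(t)\|_\infty$ is bounded by the Hardy-Littlewood maximal function of $\mathcal Z_j$ at the point $t$, as in the radial endpoint estimate of \cite{KM}. This proves \eqref{B12}.

For $0\le t\le T$ we have $\|Z_1(t)\|_2\le\|Z(t)\|_2+\|\mathcal Z_2\|_2\le C\eps_1$ by \eqref{small}. For $t\ge T$ we have $Z_1(t,r)=Z_1(T,r+t-T)$. Using the maximal function again yields \eqref{rad}.

Finally $B'=(a'-B)/r$ and $2|a'(t,r)|\le\mathcal Z(t+r)+\mathcal Z(t-r)$, where $\mathcal Z=\mathcal Z_1+\mathcal Z_2$. Since $|f|^2/|r|$ is even, the left-hand side of \eqref{force} is at most
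\[
C\|\mathcal Z\|_2\big\|(r^{-1}|f|^2)^\sharp\big\|_2+C\int_0^T\|B\|_\infty\|f\|_2\|f/r\|_2\,dt\le C\eps N^2 .
\]
\qed

The estimate \eqref{rad} expresses that the energy radiated by $S_1$ is small, whatever the size of $N_0$. From \eqref{mod1} and \eqref{B12} we also obtain
\begin{equation}\label{FL2}
\|B\|_{L^2L^\infty}+\|\gamma\|_{L^2(0,T)}+\|\jb r^2F\|_{L^2L^2}\le C(N_0+\eps_1)\le CN .
\end{equation}

We next estimate $f$ at large distances.

\noi{\bf Lemma 4.3.} {\it There exists $R_0$, depending only on $\lambda_*$, such that for sufficiently small $\eps$
\begin{equation}\label{loc}
N^2\le C\eps^2+C\iint_{|r|<R_0}|f|^2 .
\end{equation}
Furthermore, for $1\le M<\infty$ and with $C$ independent of $M$,}
\begin{equation}\label{pos}
\int_0^T[f]_M^2\,dt\le CN^2+CM^{1/4}(\eps^2+\eps N^2).
\end{equation}

\noindent{\bf Proof.} We first apply \eqref{Mor} with $g=f$, $\Gamma=F$ and $\phi(r)=\int_0^r\jb s^{-9/8}ds$. Using \eqref{Newton}, \eqref{force} with $y=0$, and \eqref{FL2}, we obtain
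\[
\iint\jb r^{-9/8}|f'|^2\le C\big(\eps^2+N_0^2+\eps N^2+(N_0+\eps_1)N\big).
\]
For small $\eps$ this implies
\begin{equation}\label{NN0}
N\le C(\eps+N_0).
\end{equation}

We next apply \eqref{Mor} to $g=\rho*f$, where $\rho$ is either $\eta$ or $\eta'$. Now
\[
\Gamma=\rho*F+A(\rho*f)-\rho*(Af).
\]
We take $\phi(r)=\phi_1(r/R)$ with $R\ge16$. Here $\phi_1$ is smooth and nondecreasing, equals 0 for $r\le1/2$ and 1 for $r\ge3$, and has a positive derivative on $[1,2]$. Let $b_0(r)$ and $b_1(r)$ be the norms of $f$ and $f'$ in $L^2(r-1,r+1)$. On the support of $\phi$,
\begin{gather*}
|g|\le Cb_0,\qquad |g'|\le C(b_0\wedge b_1),\\
|\Gamma-\rho*F|\le Cb_0\Big(r^{-2}+\int_{-1}^1|B'(r+y)|\,dy\Big).
\end{gather*}
Moreover, by \eqref{X},
\begin{equation}\label{b01}
\iint_{r\ge R/2}r^{-2}b_0^2\le CN^2,\qquad \iint_{r\ge R/2}r^{-2}b_1^2\le CR^{-7/8}N^2 .
\end{equation}

We integrate \eqref{Mor} over $[0,T]$ and estimate the terms as follows.
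\begin{itemize}
\item The boundary terms are $O(\eps^2)$.
\item The terms containing $\phi'''$ or $F$ are $O(R^{-1}N^2)$, by \eqref{b01} and \eqref{FL2}.
\item In the terms containing $B'$ we estimate $g$ and $g'$ by $b_0$. They are then $O(\eps N^2)$, by \eqref{force} with $|y|\le2$.
\item The remaining contribution of $\Gamma$ is at most $C\iint_{r\ge R/2}r^{-2}b_0(b_1+R^{-1}b_0)$, which is $O(R^{-7/16}N^2)$.
\end{itemize}
We conclude that
\begin{equation}\label{bal}
\Big|\iint\big(\phi'|g'|^2+\phi V_\lambda'|g|^2\big)\Big|\le C\Theta_R,\qquad \Theta_R=\eps^2+(\eps+R^{-1/3})N^2 .
\end{equation}
The two terms on the left have opposite signs. We use each of them in turn to estimate the other.

Let $\rho=\eta$. By \eqref{Newton}, $-V_\lambda'\ge cr^{-2}$ for $r\ge1$, with $c>0$. Hence \eqref{bal} gives
\[
\iint_{r\ge3R}r^{-2}|g|^2\le C\iint_{|r|<4R}|f|^2+C\Theta_R .
\]
Since $|f-g|\le Cb_1$ and $f$ is odd, it follows from \eqref{b01} that $N_0^2$ satisfies the same estimate. We substitute it into \eqref{NN0} and we take $R$ large and $\eps$ small. This proves \eqref{loc} with $R_0=4R$.

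Let $\rho=\eta'$. Then $|g|=|\eta*f'|\le Cb_1$, so that the term containing $V_\lambda'$ in \eqref{bal} is $O(\Theta_R)$ by \eqref{b01}. Therefore
\[
R^{-1}\iint_{R\le r\le2R}|\eta''*f|^2\le C\Theta_R .
\]
We multiply by $R^{1/4}$ and sum over dyadic $R$ with $16\le R\le M$. Since $\eta''*f$ is odd and since the region $|r|\le16$ contributes $O(N^2)$, we obtain \eqref{pos}. \qed

We can now prove local decay.

\noi{\bf Proposition 4.1.} {\it Let $\lambda_*\notin\cE$. There exist $\eps_0>0$ and $C$ such that, for $\eps\le\eps_0$, the solutions of Lemma 2.2 satisfy $N\le C\eps$ for all $T\ge2$.}

\noi{\bf Proof.} We define, for all $t\in\R$,
\[
\mathcal R=(i\partial_t-\cL_*)(\beta f)+\Pi_*Q_*a_1 .
\]
By \eqref{feq},
\begin{align*}
\mathcal R={}&i\dot\beta f+\beta(\gamma-B)f+\beta\big(\tfrac12(\lambda^2-\lambda_*^2)+V_*-V_\lambda\big)f\\
&+\beta\big(F+\Pi_*(Bq_*)\big)-\beta\Pi_*(B_2q_*)+(1-\beta)\Pi_*(B_1q_*).
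\end{align*}
We estimate the first four terms by \eqref{small}, \eqref{mod2} and \eqref{FL2}, and the fifth one by \eqref{B12}. For the last one we use \eqref{rad}, together with $|B_1|\le|r|^{-1/2}\|Z_1\|_2$ on $[0,1]$ and $[T-1,T]$. Furthermore $|\int q_*f|=|\int(q_*-q_\lambda)f|\le C\eps\|f\|_X$. Thus
\begin{equation}\label{Rest}
\|\mathcal R\|_{L^2(\R\times(-M,M))}+\Big\|\int q_*\beta f\,dr\Big\|_{L^2(\R)}\le C(M)\,\eps_1 .
\end{equation}

We now take the Fourier transform in time. Let
\[
f_+(\nu)=\int e^{i\nu t}\beta f\,dt,\qquad f_-(\nu)=\int e^{i\nu t}\beta\bar f\,dt,\qquad g=f_++f_- .
\]
The transform of $S_1$ is $Q_*g$. Since $a_1$ is retarded and $Q_*a_1\in L^2(\R^2)$, the transform of $Q_*a_1$ is $K_*(\nu)g$. This holds first for $\Im\nu>0$, and then for real $\nu$ by taking the limit. As $a_1$ is real, the functions $(\cL_*\mp\nu)f_\pm-\Pi_*K_*(\nu)g$ are the transforms of $-\mathcal R$ and $-\overline{\mathcal R}$ respectively. Moreover, by \eqref{Z1},
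\[
\int e^{i\nu(r+T)}Z_1(T,r)\,dr=\iint e^{i\nu(t+r)}S_1(t,r)=i\,\Phi_*(\nu,g(\nu)).
\]
From Plancherel's theorem, \eqref{rad} and \eqref{Rest}, we obtain
\begin{equation}\label{Dint}
\int D_M(\nu,f_+(\nu),f_-(\nu))\,d\nu\le C(M)\,\eps_1^2 .
\end{equation}

We treat the large frequencies separately. Let $\chi_0\in\mathcal C_0^\infty(\R)$ be equal to 1 on $[-R_0,R_0]$. By \eqref{B12} and \eqref{Rest}, the norms of $\chi_0\beta f$ in $L^2(\R,H^1)$ and of $\partial_t(\chi_0\beta f)$ in $L^2(\R,H^{-1})$ are $O(N)$. Hence
\[
\int_{|\nu|>\nu_0}\|\chi_0f_\pm\|_2^2\,d\nu\le\nu_0^{-1}\int\|\chi_0f_\pm\|_{H^1}\|\nu\chi_0f_\pm\|_{H^{-1}}\,d\nu\le C\nu_0^{-1}N^2 .
\]

For $|\nu|\le\nu_0$ we integrate \eqref{stat} over $\nu$, and we use \eqref{pos} and \eqref{Dint}. Since $\|(1-\beta)f\|_{L^2L^2}\le C\eps$, it follows from \eqref{loc} that
\[
N^2\le C(\nu_0^{-1}+\kappa)N^2+C(M)(\eps^2+\eps N^2)
\]
for $\kappa\le1$. Here $C$ is independent of $\nu_0$ and $\kappa$, and $M$ is given by Proposition 3.2. We choose $\nu_0$ and $\kappa$ so that $C(\nu_0^{-1}+\kappa)\le1/4$, which fixes $M$. We then choose $\eps_0$ so that $C(M)\eps_0\le1/4$. Since $N$ is finite, the result follows. \qed

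\section{Asymptotics for $(u,A)$}

We now return to the original variables.

\noi{\bf Proposition 5.1.} {\it Let $\cE$ be the countable set \eqref{Edef} and let $\lambda_*\in(0,\infty)\setminus\cE$. There exist $\eps_0>0$ and $C$, and for each $\eps\in(0,\eps_0]$ there exists $\eps'>0$, with the following property. Let $(u,A)$ be a radial finite energy solution of \eqref{S} \eqref{W} such that
\[
\|u(0)-Q_{\lambda_*}\|_{H^1}+\|\nabla(A(0)-V_{\lambda_*})\|_2+\|\partial_tA(0)\|_2\le\eps' .
\]
Then $(u,A)$ has the decomposition \eqref{dec} with \eqref{small}, and the following holds.

(1) The perturbation is square integrable in time, in the sense that
\begin{equation}\label{main}
\int_0^\infty\Big(\|\jb x^{-1}w\|_2^2+\|\jb x^{-9/16}\nabla w\|_2^2+\|B\|_\infty^2+|\dot\theta-\lambda^2/2|^2+|\dot\lambda|\Big)dt\le C\eps^2 .
\end{equation}

(2) When $t\to\infty$, $\lambda(t)$ has a limit $\lambda_+$ with $|\lambda_+-\lambda_*|\le\eps$. Moreover $e^{-i\theta(t)}u(t)$ tends to $Q_{\lambda_+}$ weakly in $H^1$ and strongly in $L^p$ for $2<p<6$.

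(3) There exists a radial finite energy solution $A_0$ of the free wave equation such that
\[
\|\nabla(A(t)-V_{\lambda_+}-A_0(t))\|_2+\|\partial_t(A-A_0)(t)\|_2\to0\qquad\hbox{when }t\to\infty.
\]

(4) The momentum distribution $|\hat w(t,\xi)|^2d\xi$, where $\hat w$ is the unitary Fourier transform in $x$, converges weakly to a measure of total mass $\|u(0)\|_2^2-\|Q_{\lambda_+}\|_2^2$.}

\noi{\bf Proof.} \underline{Part (1).} By Proposition 4.1, $N\le C\eps$ uniformly in $T$. The estimates \eqref{force} and \eqref{FL2} therefore hold with $T=\infty$. Since $r\partial_rw=f'-f/r$, they yield \eqref{main}, the term $|\dot\lambda|$ being estimated by \eqref{mod1}.

\underline{Part (2).} The convergence of $\lambda$ follows from \eqref{main}. For any test function $\varphi$, the function $\int\varphi f\,dr$ is square integrable in time. Its derivative is bounded by \eqref{feq}, so that it tends to zero. Hence $w\to0$ weakly in $H^1$. The embedding of the radial functions of $H^1(\R^3)$ in $L^p$ is compact for $2<p<6$, which gives the strong convergence.

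\underline{Part (3).} Let $S$ be the right-hand side of \eqref{Zeq}. By \eqref{Ssharp} and monotone convergence, $\int_0^\infty|S(t,s-t)|\,dt$ belongs to $L^2(ds)$. By dominated convergence,
\[
Z(t,s-t)=Z(0,s)+\int_0^tS(t',s-t')\,dt'
\]
has a limit $Z_+(s)$ in $L^2(ds)$. The function
\[
A_0(t,r)=\frac1{2r}\int_{t-r}^{t+r}Z_+(s)\,ds
\]
is a finite energy free wave, and $r\partial_tA_0+(rA_0)'=Z_+(t+r)$. Therefore
\[
\|\nabla(B-A_0)\|_2^2+\|\partial_t(A-A_0)\|_2^2=2\pi\|Z(t,\cdot)-Z_+(t+\cdot)\|_2^2\to0 .
\]
It remains to note that $V_{\lambda(t)}\to V_{\lambda_+}$ in $\dot H^1$.

\underline{Part (4).} Let $\rho\in\mathcal C_0^\infty((-\ell,\ell))$ be real and even. By \eqref{feq},
\[
\frac d{dt}\int\bar f(\rho*f)=2\Im\int(\rho*\bar f)F-\int_{\R^2}\rho(r-s)\big(A(r)-A(s)\big)\Im\big(f(r)\bar f(s)\big)\,dr\,ds .
\]
The first term is integrable in time by \eqref{FL2}. In the second one, the region $|r|\le5\ell$ contributes $O(\|f\|_X^2)$, since $|A|\le C|r|^{-1/2}$. In the region $|r|>5\ell$ we use
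\[
|A(r)-A(s)|\le\int_{-\ell}^\ell|A'(r+y)|\,dy,
\]
and the contribution is integrable in time by \eqref{Newton} and \eqref{force}.

Thus $\int\hat\rho(|\xi|)|\hat w(t,\xi)|^2d\xi$ has a limit. The functions $\hat\rho$ are dense among the real even continuous functions vanishing at infinity. The measures $|\hat w|^2d\xi$ are radial, and they are tight because $w$ is bounded in $H^1$. They therefore converge weakly. Their total mass is $\|u(0)\|_2^2-\|Q_{\lambda(t)}\|_2^2$ by \eqref{dec}. \qed

\noi{\bf Proof of Proposition 1.1.} Consider the set of $\lambda_*$ such that the two limits of Proposition 1.1 hold for all radial data in some neighborhood of $(Q_{\lambda_*},V_{\lambda_*},0)$. That set is open, because $(Q_\lambda,V_\lambda,0)$ is continuous in $\cH$. Its complement is contained in $\cE$ by Proposition 5.1. The fact that $\lambda_+$ is close to $\lambda_*$ follows from Lemma 2.2. \qed

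\noi{\bf Remark 5.1.} The same results hold for $t\to-\infty$, by time reversal. They imply that near a non exceptional ground state, the only radial solutions whose orbit is relatively compact in $\cH$ are the ground states. In particular no other radial periodic or almost periodic solution exists there.

\medskip
We end with the questions that are left open. We do not know whether $\cE$ is empty, and the proof does not decide whether a given mass is exceptional. Radial symmetry is used in an essential way. At large angular momentum the trapped modes stay away from the ground state, and we do not expect \eqref{main} to hold for them. The damping is due to the term $\partial_t^2A$, so that the result does not extend to the Hartree equation. Finally, for the solutions of Ginibre and Velo \cite{GV1,GV2,GV3}, the limiting momentum distribution is $|\hat u_+|^2d\xi$, where $u_+$ is the Schr\"odinger asymptotic state. Parts (3) and (4) of Proposition 5.1 provide the analogues of the asymptotic field and of $|\hat u_+|^2$ in the presence of a bound state. We do not claim that the limiting measure has a density, nor that $w$ follows a modified free evolution in $L^2$.

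\begin{thebibliography}{99}

\bibitem{AHS} S. Agmon, I. Herbst, E. Skibsted: Perturbation of embedded eigenvalues in the generalized $N$-body problem, Commun. Math. Phys. {\bf 122} (1989), 411--438.

\bibitem{Ba} A. Bachelot: Probl\`eme de Cauchy pour des syst\`emes hyperboliques semi-lin\'eaires, Ann. IHP (Anal. non lin.) {\bf 1} (1984), 453--478.

\bibitem{BC} D. Bambusi, S. Cuccagna: On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential, Amer. J. Math. {\bf 133} (2011), 1421--1468.

\bibitem{Bo} V. Borges: Modified scattering and asymptotic completeness for a massive Dirac-wave system in dimension three, arXiv:2611.18854.

\bibitem{BoC} V. Borges, T. Chan: Scattering for the Klein-Gordon-Schr\"odinger system in three dimensions with radial data, arXiv:2604.10366.

\bibitem{BP} V. S. Buslaev, G. S. Perelman: On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2, {\bf 164} (1995), 75--98.

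\bibitem{CL} T. Cazenave, P.-L. Lions: Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Commun. Math. Phys. {\bf 85} (1982), 549--561.

\bibitem{Cu} S. Cuccagna: The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, Commun. Math. Phys. {\bf 305} (2011), 279--331.

\bibitem{GV1} J. Ginibre, G. Velo: Long range scattering and modified wave operators for the Wave-Schr\"odinger system, Ann. Henri Poincar\'e {\bf 3} (2002), 537--612.

\bibitem{GV2} J. Ginibre, G. Velo: Long range scattering and modified wave operators for the Wave-Schr\"odinger system II, Ann. Henri Poincar\'e {\bf 4} (2003), 973--999.

\bibitem{GV3} J. Ginibre, G. Velo: Long range scattering and modified wave operators for the Wave-Schr\"odinger system III, preprint LPT Orsay 05-12 (2005).

\bibitem{GN} Z. Guo, K. Nakanishi: Global dynamics above the ground state energy for the 3D Zakharov system, arXiv:2608.14993.

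\bibitem{HIS} S. Herr, M. Ifrim, M. Spitz: Modified scattering for the three dimensional Maxwell-Dirac system, Ann. PDE {\bf 12} (2026), article 14.

\bibitem{Ka} T. Kato: Perturbation Theory for Linear Operators, Springer, 1976, Chapter VII.

\bibitem{KM} S. Klainerman, M. Machedon: Space-time estimates for null forms and the local existence theorem, Comm. Pure Appl. Math. {\bf 46} (1993), 1221--1268.

\bibitem{KSK} A. Komech, H. Spohn, M. Kunze: Long-time asymptotics for a classical particle interacting with a scalar wave field, Comm. PDE {\bf 22} (1997), 307--335.

\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz: Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. {\bf 30} (2017), 769--798.

\bibitem{Le} E. Lenzmann: Uniqueness of ground states for pseudorelativistic Hartree equations, Anal. PDE {\bf 2} (2009), 1--27.

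\bibitem{Li} E. H. Lieb: Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, Stud. Appl. Math. {\bf 57} (1977), 93--105.

\bibitem{Lo} S. {\L}ojasiewicz: Ensembles semi-analytiques, IHES lecture notes, 1965.

\bibitem{SK} H. Segur, M. D. Kruskal: Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, Phys. Rev. Lett. {\bf 58} (1987), 747--750.

\bibitem{Sh} A. Shimomura: Modified wave operators for the coupled Wave-Schr\"odinger equations in three space dimensions, Discrete Contin. Dyn. Syst. {\bf 9} (2003), 1571--1586.

\bibitem{Si} I. M. Sigal: Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Commun. Math. Phys. {\bf 153} (1993), 297--320.

\bibitem{SW} A. Soffer, M. I. Weinstein: Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. {\bf 136} (1999), 9--74.

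\end{thebibliography}
\end{document}
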